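\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\def\re{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\la{\lambda}
\def\ga{\gamma}
\def\m{{\mathfrak m}}
\def\ty{{\mathbf t}}
\def\wt{\operatorname{wt}}

\begin{document}
\title[Unmarked action spectra]{Unmarked action spectra of magnetic flows at the critical energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed oriented surface with a metric $g$ and a $1$-form $\theta$, and suppose that the magnetic flow is Anosov. We show that if zero is the least point of the action spectrum and is isolated, then the unmarked list of lengths and actions of closed orbits determines $(M,g,\theta)$ up to finite covers. Arbitrary multiplicities are allowed. As a consequence, for every Anosov metric, every exact magnetic field and almost every large flux, the semiclassical spectrum of a single magnetic Schr\"odinger operator determines the surface, the metric and the potential among systems that are Anosov at its critical energy. The proof recovers the marking from the closed orbits of bounded action.
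\end{abstract}

\maketitle

\section{Introduction}

A {\it magnetic system} is a triple $(M,g,\theta)$, where $M$ is a closed connected oriented surface, $g$ is a smooth metric and $\theta$ is a smooth 1-form. Its {\it magnetic geodesics} are the unit speed solutions of
\[\Big\langle \frac{D\dot\ga}{dt},\,\cdot\,\Big\rangle=d\theta(\dot\ga,\cdot).\]
They define a flow on the unit circle bundle $SM$, and we call the system {\it Anosov} if this flow is Anosov. Two systems are {\it equivalent} if there is an isometry $f$ between them such that $f^*\theta_2-\theta_1$ or $f^*\theta_2+\theta_1$ is exact. They are {\it commensurable} if they have equivalent finite covers.

The {\it action} of a closed curve $\sigma$ of length $\ell(\sigma)$ is
\[A(\sigma)=\ell(\sigma)-\int_\sigma\theta\in\re .\]
The {\it action spectrum} $\mathcal S$ is the set of actions of the closed magnetic geodesics. To record lengths and multiplicities as well, we use the measures
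\[\mathcal M_\kappa=\sum_\ga \frac1{n_\ga}\,|\det(I-P_\ga)|^{-\kappa}\,\delta_{(A(\ga),\ell(\ga))},\qquad \kappa\ge0 .\]
Here $\ga$ runs over all closed orbits, $n_\ga$ is the number of times $\ga$ covers a primitive orbit, and $P_\ga$ is the linearized Poincar\'e map. Knowing $\mathcal M_0$ amounts to knowing the pairs $(A,\ell)$ of the primitive orbits with their multiplicities. The measure $\mathcal M_{1/2}$ is the one in the trace formula.

N. Dairbekov and G. Paternain \cite{DP} proved that, for a fixed metric, an Anosov magnetic flow has no nontrivial deformation preserving its action spectrum (taken modulo $1$). They deduced a spectral rigidity theorem in the spirit of V. Guillemin and D. Kazhdan \cite{GK}. The global problem has since been solved when each length is {\it marked} by a free homotopy class. This is due to C. Croke \cite{Cr} and J.-P. Otal \cite{O} in negative curvature, to C. Guillarmou, T. Lefeuvre and G. Paternain \cite{GLP} for Anosov metrics, and to V. Assenza, J. de Simoi, J. Marshall Reber and I. Terek \cite{ADMT}, building on \cite{E}, for magnetic flows; see also \cite{BMR}.

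Eigenvalues, however, carry no marking. A deformation supplies one by continuity, but two unrelated systems do not, and T. Sunada's construction \cite{Su} shows that they can be isospectral without being equivalent. The published results on unmarked spectra in variable negative curvature that we know of are infinitesimal, or local \cite{DDMO,H}, or keep the metric fixed and assume that lengths are simple \cite{DF}.

Our first theorem is global and unmarked. Its hypothesis concerns only the set $\mathcal S$:
\begin{equation}
0\ \text{\it is the least element of}\ \mathcal S\ \text{\it and is isolated in}\ \mathcal S.\tag{G}
\end{equation}

\medskip

\noindent{\bf Theorem A.} {\it Let $(M_1,g_1,\theta_1)$ and $(M_2,g_2,\theta_2)$ be Anosov magnetic systems, and suppose that the first satisfies {\rm (G)}. If they have the same measure $\mathcal M_\kappa$ for some $\kappa\geq0$, then they are commensurable.}

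\medskip

Put $s(\theta)=\sup_\sigma \ell(\sigma)^{-1}\int_\sigma\theta$, the supremum being over all closed curves. Then $s(\theta)^2/2$ is Ma\~n\'e's critical value. Condition (G) forces $s(\theta)=1$, so we are working at the critical energy. This restricts neither the metric nor, when $s(\theta)<1$, the field $d\theta$, because we may add a {\it flux} $c\in H^1(M,\re)$ to $\theta$ without changing the flow. We always represent $c$ by a harmonic form.

\medskip

\noindent{\bf Theorem B.} {\it Let $(M,g,\theta)$ be Anosov with $s(\theta)<1$. Then $(M,g,\theta+c)$ satisfies {\rm (G)} for all $c$ in an open subset of full measure of the convex hypersurface $\{c: s(\theta+c)=1\}$.}

\medskip

Consider now the operators
\[P_\hbar=\tfrac12(-i\hbar d+\theta)^*(-i\hbar d+\theta).\]
Two systems are {\it isospectral at $E$} if there is an open interval containing $E$ in which their eigenvalues agree, with multiplicities, for all small $\hbar>0$. A system is {\it Anosov at energy $E$} if $(M,g,\theta/\sqrt{2E})$ is Anosov.

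\medskip

\noindent{\bf Theorem C.} {\it
\begin{enumerate}
\item Let $(M,g,\theta)$ be Anosov and satisfy {\rm (G)}. Every Anosov system isospectral to it at $1/2$ is commensurable with it. Up to equivalence there are only finitely many such systems.
\item Let $g$ be any metric with Anosov geodesic flow and let $\theta$ be any $1$-form. For almost every $c$ outside a bounded subset of $H^1(M,\re)$ the following holds, with $E=s(\theta+c)^2/2$. Every system that is Anosov at energy $E$ and isospectral at $E$ to $(M,g,\theta+c)$ is equivalent to $(M,g,\theta+c)$.
\end{enumerate}}

\medskip

In (2) only a finite dimensional parameter is generic; the metric and the field are arbitrary. Condition (G) passes to finite covers, so Sunada's construction shows that commensurability cannot be replaced by equivalence in Theorem A or in (1).

Taking $\theta=0$ in Theorem B and applying Theorem A to a multiple of $c$, we obtain a statement about ordinary geodesics.

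\medskip

\noindent{\bf Corollary.} {\it For every Anosov surface $(M,g)$ there is an open cone $\mathcal C\subset H^1(M,\re)$ of full measure with the following property. Let $c\in\mathcal C$, let $(M',g')$ be an Anosov surface and let $c'\in H^1(M',\re)$. If the pairs $(\ell(\ga),c(\ga))$ and $(\ell(\ga'),c'(\ga'))$ of oriented primitive closed geodesics agree with multiplicities, then $(M,g)$ and $(M',g')$ have a common finite Riemannian cover.}

\medskip

The cone contains integral classes, so one integer per geodesic is enough.

The proof of Theorem A has two parts. Under (G), a closed orbit of bounded action spends almost all its time near finitely many orbits of zero action. An inclusion--exclusion argument on these long stays shows that the two flows have the same heteroclinic chains, whatever coincidences occur among their periods. We then use the affine structures on stable and unstable leaves to assemble the matched chains into an isomorphism between finite index subgroups of the fundamental groups. At that point \cite{ADMT} applies.

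Expansions of periods near a homoclinic orbit have been used for marked problems, notably in \cite{BDKL,DKL}. The last step in the proof of Theorem B is close to a theorem of D. Massart \cite{Ma}, and its first step uses short periodic approximations in the manner of \cite{BQ}.

\section{Preliminaries}

Let $(M,g,\theta)$ be Anosov and let $\Gamma=\pi_1(M)$. Let $\pi:SM\to M$ be the projection and $\alpha$ the canonical contact form, and put $\tau=\alpha-\pi^*\theta$. The flow spans the kernel of $d\tau$, and $A(\ga)=\int_\ga\tau$ for a closed orbit. We shall use four known facts.

\smallskip

(F1) The weak stable and unstable bundles are transverse to the fibres \cite{PP}. Hence closed orbits have positive multipliers and zero Maslov index. The genus is at least two, and the flow is bi-H\"older orbit equivalent to the geodesic flow of a hyperbolic metric, compatibly with $\Gamma$ \cite{Gh}.

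The orbit space $\mathcal G$ of the lifted flow on $S\widetilde M$ is therefore the set of pairs $o=(o^-,o^+)$ of distinct points of the circle $\partial\widetilde M$. It is a smooth surface with the area form $d\tau$. Unstable leaves are given by fixing $o^-$, and stable leaves by fixing $o^+$. The lifts of a closed orbit form a closed discrete subset of $\mathcal G$.

\smallskip

(F2) Each stable or unstable leaf of $\mathcal G$ carries a smooth complete affine structure. These structures are $\Gamma$-invariant and depend continuously on the leaf in the $C^1$ topology. This is the non-stationary linearization of \cite{KL}. If $o$ and $o'$ lie on one leaf, we write $\overrightarrow{oo'}\in T_o\mathcal G$ for the vector from $o$ to $o'$.

\smallskip

(F3) Each nontrivial free homotopy class contains exactly one closed magnetic geodesic, and it minimizes $A$ in its class. Contractible closed curves have $A\geq0$. See \cite{BP,CIPP}. Thus $\mathcal S\subset[0,\infty)$ if and only if $s(\theta)\le1$. In that case there is a $C^1$ function $u$ on $M$ with $|du+\theta|\le1$ \cite{FS}. The continuous function
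\[\delta(x,v)=1-(du+\theta)_x(v)\ge0\]
has integral $A(\ga)$ over each closed orbit $\ga$, and $\pi$ is injective on $\{\delta=0\}$.

\smallskip

(F4) Suppose that two Anosov systems $(g_1,\theta_1)$ and $(g_2,\theta_2)$ on the same surface have closed magnetic geodesics of equal length in every free homotopy class. Then there is a diffeomorphism $f$ isotopic to the identity with $f^*g_2=g_1$ and $f^*d\theta_2=d\theta_1$. This is the exact case of the main theorem of \cite{ADMT}.

\smallskip

We call a primitive closed orbit of zero action {\it minimal}.

\begin{Lemma}\label{outside}
Assume {\rm (G)}. There are finitely many minimal orbits. For every neighbourhood $U$ of their union and every $D$, the closed orbits of action at most $D$ spend a uniformly bounded time outside $U$.
\end{Lemma}

\begin{proof}
Minimal orbits lie in $\{\delta=0\}$, so they project to disjoint simple closed curves. These are essential and no two are homotopic as oriented curves, so there are finitely many.

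Fix a small $\varepsilon>0$. If an orbit of action at most $D$ spends a long enough time outside $U$, then it visits one $\varepsilon$-ball centred outside $U$ at more than $D/\varepsilon+1$ well separated times. Between two consecutive visits the integral of $\delta$ is at most $\varepsilon$. The closing lemma gives a closed orbit of action $O(\varepsilon)$ passing within $O(\varepsilon)$ of the complement of $U$. For small $\varepsilon$ it does not cover a minimal orbit, which contradicts (G).
\end{proof}

\section{Proof of Theorem A}

The weights in $\mathcal M_\kappa$ are positive, so the two systems have the same action spectrum and both satisfy (G). For a closed orbit we write
\[V(\ga)=(A(\ga),\ell(\ga)),\qquad \wt(\ga)=|\det(I-P_\ga)|^{-\kappa}.\]

Choose an iterate of each minimal orbit of each system, so that the periods of any two chosen iterates are equal or incommensurable. For a minimal orbit $a$, let $\ell_a$ and $\la_a>1$ be the period and the multiplier of the chosen iterate.

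By the smooth normal form at an area preserving saddle \cite{St,BLW}, there is a section to $a$ with coordinates in which $d\tau=dx\wedge dy$ and the first return map has the form below. So does the return map of the chosen iterate:
\[f_a(x,y)=\big(xe^{G(xy)},ye^{-G(xy)}\big),\qquad e^{G(0)}=\la_a .\]
By moving the section along the flow we make the return time a function of $xy$. Indeed, the relevant cohomological equation is formally solvable modulo series in $xy$, and flat functions are coboundaries \cite{BLW}. After adding an exact form to $\tau$ we may assume that $\tau=x\,dy$ on each section. On the two axes, $x$ and $y$ are the affine coordinates of (F2), since smooth linearizations are unique.

A {\it link} is a non-periodic orbit that is asymptotic to minimal orbits in both time directions. It leaves one section through points $(x,0)$ and arrives at another through points $(0,y)$. Choose one point of each kind, and let $J$ be the upper left entry of the derivative of the flow map between them. Transversality gives $J\neq0$. The number
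\[R=Jxy\]
depends only on the link. If $x$ and $y$ are taken in fixed fundamental domains, then $|J|$ grows exponentially with the travel time. Hence only finitely many links have $|R|$ below a given bound.

Fix a small $\rho>0$, the same for both systems, such that no number $\rho\la_a^{j}$, $j\in\Z$, equals $|xy|$ for points $(x,0)$ and $(0,y)$ of links in the section of $a$. This excludes only countably many $\rho$.

A {\it chain of size} $k\ge1$ is a cyclic sequence of links $b_1,\dots,b_k$ with $k$ {\it junctions}. At the $j$th junction $b_j$ arrives at a minimal orbit $a_j$ from which $b_{j+1}$ leaves. The junction consists of a point $(0,y_j)$ of $b_j$ and a point $(x_j,0)$ of $b_{j+1}$ with
\begin{equation}\label{norm}
\rho/\la_j<|x_jy_j|<\rho ,
\end{equation}
given up to applying the first return map to both points. Here $\la_j=\la_{a_j}$, and likewise $\ell_j=\ell_{a_j}$. A {\it chain of size} $0$ is a closed orbit of positive action.

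A {\it passage} of an orbit is a maximal run of consecutive returns to a fixed small box in one of the sections, along a hyperbola $xy=I\ne0$. Its {\it depth} is the integer $l$ with $\rho/\la_a<|I|\la_a^l\le\rho$.

Let $w$ be a chain, and let $m\in(\N\cup\{\infty\})^k$ have large entries. We obtain a chain $w[m]$ by closing each junction with $m_j<\infty$. This means replacing it by a passage that goes from near $(0,y_j)$ to near $(x_j,0)$ in $m_j$ iterations of $f_{a_j}$. The new passage has depth $m_j$. Put
\[z_j=\la_j^{-m_j},\qquad \mathbf z(m)=(z_j,\,m_jz_j)_{1\le j\le k}\in\re^{2k},\]
where both entries are zero if $m_j=\infty$.

\begin{Lemma}\label{glue}
The chain $w[m]$ exists and is unique when all $m_j$ are large. There are smooth functions $F_w$ and $W_w$ near $0\in\re^{2k}$, with $W_w(0)>0$, such that for finite $m$
\[V(w[m])=\Big(0,\sum m_j\ell_j\Big)+F_w(\mathbf z(m)),\qquad
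\wt(w[m])=W_w(\mathbf z(m))\prod z_j^{\kappa}.\]
Write $V(w)=(A(w),\ell(w))=F_w(0)$. Then
\begin{equation}\label{exp}
A(w[m])=A(w)-\sum_j x_jy_jz_j-\sum_j\frac{(x_{j-1}y_{j-1})(x_jy_j)}{R(b_j)}\,z_{j-1}z_j+\cdots,
\end{equation}
where each omitted term contains some $z_j^2$ or has degree at least three in $z$.
\end{Lemma}

\begin{proof}
Let the $j$th passage go from $(\xi_j,y_j')$ to $(x_j',\eta_j)$. Then
\[\xi_j=t_jx_j',\quad \eta_j=t_jy_j',\quad t_j=e^{-m_jG(I_j)},\quad I_j=t_jx_j'y_j'.\]
Substitute $t_j=z_j\sigma_j$. The resulting equation for $\sigma_j$ is smooth in $z_j$, $m_jz_j$, $x_j'$ and $y_j'$, and it has a unique solution near $1$.

The flow map along $b_j$ has a generating function $S_j(\eta_{j-1},\xi_j)$, with
\[x'_{j-1}=\partial_\eta S_j,\qquad y_j'=\partial_\xi S_j,\qquad \partial_\eta\partial_\xi S_j(0,0)=1/J_j .\]
We normalize it so that the integral of $\tau$ along the orbit is $\xi_jy_j'-S_j$. The implicit function theorem solves all these equations uniquely, and the solution is smooth in $\mathbf z$.

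The $j$th passage has action $-m_j\int_0^{I_j}uG'(u)\,du$ and duration $m_j\ell_j+m_jI_j\cdot(\text{a smooth function of }I_j)$. This gives $F_w$. The matrix $z_j\,df_{a_j}^{m_j}$ is smooth in $\mathbf z$ and equals $\operatorname{diag}(1,0)$ at $0$. Hence $\operatorname{tr}P_{w[m]}\prod z_j$ is smooth and equals $\prod J_j\ne0$ at $0$. This gives $W_w$.

Let $Q_j$ be the quadratic part of $S_j$. Up to omitted terms, Euler's identity gives
\[\sum I_j=\sum x_jy_jz_j+2\sum Q_j,\qquad \sum S_j=\sum S_j(0)+2\sum I_j-\sum Q_j .\]
Since the action is $\sum(I_j-S_j)$ up to omitted terms, it equals $A(w)-\sum x_jy_jz_j-\sum Q_j$. The mixed term of $Q_j$ is $y_{j-1}x_jz_{j-1}z_j/J_j$, and $R(b_j)=J_jx_{j-1}y_j$. This proves (\ref{exp}).
\end{proof}

If only some junctions are closed, the functions of the resulting chain are obtained from $F_w$ and $W_w$ by freezing the corresponding variables, adding $(0,m_j\ell_j)$ and multiplying by $z_j^\kappa$. Note also that $A(w)>0$, by (G).

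\begin{Lemma}\label{compact}
For each $D$, the chains of action at most $D$ have the following properties.
\begin{enumerate}
\item Their sizes are bounded, and their actions form a countable compact set.
\item The number of them with $\ell(w)\le n$ is bounded by a polynomial in $n$. If $\ell(w)$ is large, then $w$ has a passage of depth at least $c\,\ell(w)$, where $c>0$ is fixed.
\item The functions $F_w-F_w(0)$ and $W_w$ can be chosen bounded in every $C^r$ norm on a fixed neighbourhood of $0$.
\item There is $m_1$ such that any of their junctions can be closed at any depths $\geq m_1$. Conversely, any set of their passages of depths $\ge m_1$ is obtained by closing junctions of a unique chain.
\end{enumerate}
\end{Lemma}

\begin{proof}
Apply Lemma \ref{outside} to $w[m]$ with $m$ large. It shows that the number of junctions and deep passages is bounded, and so is the time spent away from the minimal orbits.

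Given a sequence of such chains, pass to a subsequence in which each deep passage has depth that is bounded or tends to infinity. The pieces between junctions and passages of the second kind have bounded duration, and they converge to links. The choice of $\rho$ makes (\ref{norm}) strict in the limit. By the uniqueness in Lemma \ref{glue}, the subsequence eventually has the form $w[m]$ for one chain $w$, with all $m_j\to\infty$ (infinite values are allowed).

There are only countably many chains, so it follows that finitely many families $\{w^i[m]\}$ cover all those of action at most $D$. In each family the entries of $m$ may be required to be as large as we please.

Statements (1)--(3) now follow from Lemma \ref{glue} applied to the $w^i$. For (4), take $m_1$ larger than the thresholds of these families and than the depths of the passages of the $w^i$. Opening a passage of depth $\ge m_1$ then amounts to setting an entry of $m$ equal to $\infty$, and uniqueness follows from shadowing.
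\end{proof}

A {\it labelled} chain is one whose junctions are numbered $1,\dots,k$ in any order, not necessarily the cyclic one. From now on indices refer to the labels. The Taylor series of $F_w$ and $W_w$, evaluated at $\mathbf z(m)$, give formal series $\widehat F_w$ and $\widehat W_w$ with entries in the integral domain $\re[m][[z]]$.

The {\it type} $\ty$ of a labelled chain consists of its size, the pairs $(\ell_j,\la_j)$, and $\widehat F_w$. It determines $V(w)$, so each type contains finitely many labelled chains. Put
\[\Delta(\ty)=\sum_{w\text{ of type }\ty}\pm\widehat W_w ,\]
with the sign $+$ for the first system and $-$ for the second. In size $0$ the type is $V(\ga)$, and we use $\wt(\ga)/n_\ga$ in place of $\widehat W_w$. Our hypothesis says that $\Delta$ vanishes in size $0$.

\begin{Lemma}\label{match}
$\Delta(\ty)=0$ for every type. In particular, every type that occurs in one system occurs in the other.
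\end{Lemma}

\begin{proof}
The second statement follows from the first because $W_w(0)>0$.

Suppose that the first is false. The actions of the types with $\Delta\neq0$ lie in a countable closed set, so one of them, $D$, is isolated among them. Let $k\geq1$ be the largest size of a type with action $D$ and $\Delta\ne0$, and let $\mathcal T$ be the set of all such types of size $k$. Choose $\ty\in\mathcal T$ with $(\log\la_k)/\ell_k$ as large as possible, and let $w_0$ be a chain of this type.

We take $m=(m',m_k)=(n,\dots,n)+\sigma$ with $n\to\infty$. The vector $\sigma\in\N^k$ and a constant $Q$ will be fixed at the end. A quantity is {\it negligible} if it is $O(e^{-Cn})$ for every $C$.

Taylor's formula and Lemma \ref{compact}(3) give the following principle for chains of action at most $D+1$, polynomially many in $n$. Let all entries of $l$ be at least a fixed multiple of $n$. Then $V(w[l])$ is the same, up to a negligible error, for all $w$ of one type. If $l$ is finite and $\Delta$ vanishes on this type, then $\sum\pm\wt(w[l])$ is negligible. The estimates are uniform.

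\smallskip

{\it Step 1: a negligible sum.} Let $t=A(w_0[\infty,m_k])-D$, where $\infty$ means that the first $k-1$ junctions are left open. By (\ref{norm}) and (\ref{exp}), $|t|$ is comparable to $\la_k^{-m_k}$.

Let $\varphi$ be a cutoff on $\re$ equal to $1$ within $|t|/4$ of $D+t$ and supported within $|t|/2$ of it. Let $\psi$ be a cutoff on $\re^2$ equal to $1$ within $e^{-Qn}$ of $V(w_0[m])$ and supported within twice this distance. We can take both with Lipschitz constants $e^{O(n)}$. Consider
\[Y=\sum_v\pm\,\varphi(A(v))\,\psi\big(V(v[m'])\big)\,\wt(v[m']).\]
Here $v$ runs over the labelled chains of size $k-1$, in both systems, whose pairs $(\ell_j,\la_j)$ are the first $k-1$ pairs of $\ty$. If $k=1$ we include the factor $1/n_v$.

A chain that contributes has $\ell(v)=m_k\ell_k+O(1)$, so there are polynomially many. Its action is close to $D$ and different from $D$, so $\Delta$ vanishes on its type. Therefore $Y$ is negligible.

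\smallskip

{\it Step 2: opening the deep passages.} By Lemma \ref{compact}(2) there is $c\in(0,1)$ such that every contributing $v$ has a passage of depth at least $cn$. If it has $N\geq1$ such passages, then
\[1=\sum_{r\geq1}\frac{(-1)^{r-1}}{r!}\,N(N-1)\cdots(N-r+1).\]
The product counts ordered $r$-tuples of these passages. Opening them by Lemma \ref{compact}(4), we get
\[Y=\sum_{r\ge1}\frac{(-1)^{r-1}}{r!}\sum_{w,\,l}\pm\,\varphi\big(A(w[\infty,l])\big)\,\psi\big(V(w[m',l])\big)\,\wt(w[m',l]).\]
Now $w$ is a labelled chain of size $k-1+r$ with the same first $k-1$ pairs, and $l\in\N^r$ has entries at least $cn$. When $k=1$ the factor $1/n_v$ has disappeared, because the $n_v$ rotations of a tuple give the same labelled chain.

There are polynomially many nonzero terms, and in them $A(w)$ is close to $D$. Group the terms by the type of $w$ and by $l$. The types with $\Delta=0$ make a negligible contribution. By the choice of $D$ and $k$, the only terms left have $r=1$ and $w$ of some type $\ty'\in\mathcal T$.

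Let $(\ell',\la')$ be the last pair of $\ty'$. If the term is nonzero, the supports of $\varphi$ and $\psi$ give
\begin{equation}\label{two}
l\log\la'=m_k\log\la_k+O(1),\qquad \ell(w)+l\ell'=\ell(w_0)+m_k\ell_k+o(1).
\end{equation}
By the choice of $\ty$, the first relation implies $l\ell'\geq m_k\ell_k-O(1)$. The second then bounds $\ell(w)$ from above. So $\ty'$ belongs to a finite set $\mathcal T_0$, which does not depend on $n$, $\sigma$ or $Q$.

\smallskip

{\it Step 3: separating finitely many types.} Let $\ty'\in\mathcal T_0$. If $\ell'\ne\ell_k$, then $\ell'$ and $\ell_k$ are incommensurable. By equidistribution, the second relation in (\ref{two}) can then hold only for a set of $n$ of density zero. We restrict $n$ to the complement of these finitely many sets.

If $\ell'=\ell_k$, then for large $n$ the relations (\ref{two}) force $\la'=\la_k$ and $l=m_k+d$, where the integer $d$ depends only on $\ty'$. The difference
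\[V(w[m',m_k+d])-V(w_0[m])\]
has a formal expansion $E_{\ty'}$. If $d\neq0$, its $z_k$ term is nonzero by (\ref{norm}) and (\ref{exp}). If $d=0$, it vanishes only when $\ty'=\ty$.

Let $E=\sum_q p_q(m)z^q$ be the product of $\Delta(\ty)$ and one nonzero component of each $E_{\ty'}$ with $\ty'\ne\ty$. Then $E\neq0$. Among the $q$ with $p_q\ne0$, keep those for which $\sum q_j\log\la_j$ has its least value $\kappa_0$. The sum of their terms is a nonzero exponential polynomial in $m$, so it is nonzero at some $\sigma\in\N^k$. Fix this $\sigma$.

Any function with expansion $E$ then equals $e^{-\kappa_0n}(p(n)+o(1))$, where $p$ is a nonzero polynomial. The functions whose expansions we multiplied are bounded. Hence each of them is at least $e^{-C_1n}$ in absolute value, for some $C_1$ and all large $n$.

Take $Q>C_1$. Then $\psi$ removes all the types $\ty'\ne\ty$. For the type $\ty$ we have $l=m_k$ and $\varphi=\psi=1$. Up to a negligible error, therefore,
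\[Y=\prod z_j^\kappa\sum_{w\text{ of type }\ty}\pm W_w(\mathbf z(m)).\]
This is at least $e^{-C_2n}$ in absolute value, which contradicts Step 1.
\end{proof}

We now turn matched chains into a map between fundamental groups. Reversing time identifies the flow of $(M_2,g_2,\theta_2)$ with that of $(M_2,g_2,-\theta_2)$. It reverses the cyclic order of chains and preserves their types. To treat both signs at once, let $\mathcal G_2$ denote the disjoint union of the orbit spaces of these two systems.

A {\it match at} $o_1\in\mathcal G_1$ is a triple $\m=(o_1,o_2,B)$. Here $o_2\in\mathcal G_2$, and $B:T_{o_1}\mathcal G_1\to T_{o_2}\mathcal G_2$ is a linear map that preserves the area forms, the unstable directions and the stable directions. The groups $\Gamma_1$ and $\Gamma_2$ act on matches.

By (F2), $\m$ determines an affine map from the unstable leaf of $o_1$ to that of $o_2$. This gives a homeomorphism $\Psi^u_\m:\partial\widetilde M_1\to\partial\widetilde M_2$, defined on forward endpoints and extended by $o_1^-\mapsto o_2^-$. At each point of the leaf there is a unique match that determines the same affine map. We say that it is obtained from $\m$ by {\it sliding}. In the same way we define $\Psi^s_\m$ and sliding along stable leaves. Sliding is continuous, reversible and equivariant.

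Fix a lift $p\in\mathcal G_1$ of a minimal orbit $a$, and let $Z\subset\Gamma_1$ be its stabilizer. For $\ga\in\Gamma_1\setminus Z$, the orbit
\[b_\ga=(p^-,\ga p^+)\]
covers a link from $a$ to $a$. Given a match $\m$ at $p$, slide it to $b_\ga$, then slide it to $\ga p$, and then apply $\ga^{-1}$. Call the result $H_\ga\m$. This is a bijection of the set of matches at $p$, and it commutes with $\Gamma_2$.

Let $\mathcal P$ be the set of matches at $p$ whose second point covers a minimal orbit, taken modulo $\Gamma_2$. We regard $H_\ga$ as a partially defined injection of $\mathcal P$. When $\m$ and $H_\ga\m$ both lie in $\mathcal P$, the match slid to $b_\ga$ pairs $b_\ga$ with a link of the second system, which we call its {\it $\m$-partner}. For a link $b$, let $V(b)$ consist of the integral of $\tau$ and the travel time between its points in fixed fundamental domains.

\begin{Lemma}\label{words}
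Each $H_\ga$ has finite domain in $\mathcal P$. For any $\ga_1,\dots,\ga_k\in\Gamma_1\setminus Z$ with $k\ge3$ there are $\m_0,\dots,\m_k=\m_0$ in $\mathcal P$ with $H_{\ga_j}\m_{j-1}=\m_j$. They can be chosen so that the $\m_{j-1}$-partners $b_j'$ of the $b_{\ga_j}$ satisfy
\[\sum V(b_j')=\sum V(b_{\ga_j})+O(k).\]
\end{Lemma}

\begin{proof}
In the coordinates of the sections, an element of $\mathcal P$ is a minimal orbit together with a matrix $\operatorname{diag}(c,1/c)$. The number $c$ is taken modulo powers of the multiplier of that orbit. Let $x_\ga$ and $y_\ga$ be the affine coordinates of $b_\ga$ and $\ga^{-1}b_\ga$ on the two leaves through $p$. From the definition of $R$,
\[R(b_\ga)=d\tau\big(\overrightarrow{b_\ga p},\overrightarrow{b_\ga (\ga p)}\big).\]
Matches preserve area. Hence $H_\ga$ sends $(a',c)$ to $(a'',c')$ if and only if there is a link $b'$ from $a'$ to $a''$ with
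\[R(b')=R(b_\ga)\]
that passes through $(cx_\ga,0)$ and $(0,y_\ga/c')$. Only finitely many links have a given value of $R$, so the domain is finite.

Form a chain from $b_{\ga_1},\dots,b_{\ga_k}$. At the $j$th junction use the product $\la_a^{d_j}x_{\ga_{j+1}}y_{\ga_j}$, with the integer $d_j$ chosen to satisfy (\ref{norm}). Lemma \ref{match} gives a chain of the same type in the second system. By (\ref{exp}), the type determines the products at the junctions, which junctions are adjacent, and the value of $R$ on the link between them. After reversing time if necessary, the two chains therefore have the same cyclic order, the same products $x_j'y_j'$ and the same values of $R$.

Put $c_j=y_{\ga_j}/y_j'$. Then $x'_j=\la_a^{d_j}c_jx_{\ga_{j+1}}$. All the junctions have multiplier $\la_a$, so the next link also passes through $(c_jx_{\ga_{j+1}},0)$. Thus $\m_j=(a_j',c_j)$ has the required property. The last assertion holds because the two chains have the same $V$.
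\end{proof}

For a word $\mathbf w$ in the letters $\Gamma_1\setminus Z$, let $H_{\mathbf w}$ be the corresponding composition of partial maps. Among the words of length at least three, choose $\mathbf w$ for which the domain is smallest. Let $\mathcal P^+$ be the domain of $H_{\mathbf w}$ and $\mathcal P^-$ its image. These are finite non-empty sets of the same size. For each letter $\ga$, the domain of $H_{\mathbf w\ga\mathbf w}$ lies in $\mathcal P^+$ and cannot be smaller. Therefore
\begin{equation}\label{bij}
H_\ga(\mathcal P^-)=\mathcal P^+\qquad\text{for every }\ga\in\Gamma_1\setminus Z .
\end{equation}

\begin{Lemma}\label{virtual}
Let $\m$ represent an element of $\mathcal P^-$ and put $\Psi=\Psi^u_\m$. Then $\{\ga\in\Gamma_1:\Psi\ga\Psi^{-1}\in\Gamma_2\}$ has finite index in $\Gamma_1$.
\end{Lemma}

\begin{proof}
For $\eta\ne p^-$, let $\m_\eta$ be obtained by sliding $\m$ to $(p^-,\eta)$, and put $\Theta_\eta=\Psi^s_{\m_\eta}$. Then $\Theta_\eta(\eta)=\Psi(\eta)$. The homeomorphism $\Theta_\eta$ depends continuously on $\eta$. Indeed, pointwise continuity away from $\eta$ follows from (F2), and monotonicity makes it uniform. We claim that $\Theta_\eta=\Psi$.

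Fix $\beta\in\Gamma_1\setminus Z$ and let $r=\beta p$. For $\eta\notin\{p^-,r^-\}$, slide $\m_\eta$ along its stable leaf to $(r^-,\eta)$, and then along the unstable leaf to $r$. Let $o(\eta)\in\mathcal G_2$ be the second point of the resulting match. It is continuous in $\eta$, and its backward endpoint is $\Theta_\eta(r^-)$.

Suppose that $\eta=\ga p^+$ with $\ga\notin Z\cup\beta Z$. The stable leaf in question then contains $\ga p$, so the resulting match is
\[\beta\,H_{\beta^{-1}\ga}^{-1}H_\ga\m .\]
By (\ref{bij}), its second point covers a minimal orbit. Such $\eta$ are dense, and the lifts of the minimal orbits form a closed discrete set. Hence $o(\eta)$ is locally constant.

It follows that $\Theta_\eta(r^-)$ is constant on each of the two arcs between $p^-$ and $r^-$. Letting $\eta\to r^-$, we see that both constants equal $\Psi(r^-)$. The points $r^-=\beta p^-$ are dense, so the claim follows.

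Now take $\eta=\ga p^+$ with $\ga\notin Z$. The claim gives
\[\Psi\circ\ga=\Psi^s_{H_\ga\m}.\]
Modulo $\Gamma_2$, the right-hand side takes finitely many values. So $\Gamma_1\setminus Z$ is covered by finitely many cosets of the subgroup in the statement. Since $\Gamma_1$ is the union of $\Gamma_1\setminus Z$ and a translate of it, that subgroup has finite index.
\end{proof}

We can now finish the proof of Theorem A. Choose a representative $\m$ of each element of $\mathcal P^-$. Let $\Gamma'$ be the intersection of the subgroups given by Lemma \ref{virtual}. We obtain finitely many injective homomorphisms
\[\iota_\m:\Gamma'\to\Gamma_2,\qquad \iota_\m(\ga)=\Psi^u_\m\ga(\Psi^u_\m)^{-1}.\]
Their images have finite index, because subgroups of infinite index in $\Gamma_2$ are free. For a deck transformation $\ga\neq1$, write $V(\ga)$ for the value on the closed orbit that it represents.

Let $\ga\in\Gamma'\setminus Z$. Apply Lemma \ref{words} to the word $\mathbf w$ followed by the single letter $\ga^N$. The letters of $\mathbf w$ have finitely many possible partners. So for some $\m\in\mathcal P^-$, the link $b_{\ga^N}$ and its $\m$-partner have the same $V$, up to an error independent of $N$.

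If $p'$ is the second point of $\m$, this partner is $(p'^-,\iota_\m(\ga)^Np'^+)$. By shadowing, the two values are
\[NV(\ga)+O(1)\qquad\text{and}\qquad NV(\iota_\m\ga)+O(1).\]
One $\m$ occurs for infinitely many $N$. Thus for each $\ga\in\Gamma'\setminus Z$ there is an $\m$ with $V(\iota_\m\ga)=V(\ga)$.

Let $M'=\widetilde M_1/\Gamma'$. By (F1), each $\iota_\m$ is induced by an orbit equivalence between finite covers. So $V(\iota_\m\ga)-V(\ga)$ is the integral over $\ga$ of a continuous function $E_\m:SM'\to\re^2$. The periodic measures are dense in the convex set of invariant probability measures \cite{Si}. Hence this set is the union of the finitely many closed affine slices $\{\mu:\int E_\m\,d\mu=0\}$. One slice must then be the whole set. For that $\m$ we have $V\circ\iota_\m=V$ on all of $\Gamma'$.

Realize $\iota_\m$ by a diffeomorphism from $M'$ to a finite cover of $M_2$. We obtain two Anosov systems on $M'$, lifted from $(g_1,\theta_1)$ and from $(g_2,\pm\theta_2)$, with the same marked lengths and actions. By (F4) we may assume that their metrics and fields coincide. The difference of their potentials is then closed. It has zero integral over every closed magnetic geodesic, so it is exact. This proves Theorem A.

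\section{Proof of Theorem B}

Write $A_c$ for the action of $\theta+c$, and put $\mathcal K=\{c:s(\theta+c)\le1\}$. This is a convex body with $0$ in its interior. Fix dual Euclidean norms on homology and cohomology. Since $s(\theta)<1$, every closed curve $\sigma$ satisfies
\begin{equation}\label{len}
\ell(\sigma)\le C\big(A_c(\sigma)+|[\sigma]|\big)\qquad (c\in\mathcal K).
\end{equation}
We also have
\begin{equation}\label{dual}
A_c(\sigma)\ge (c'-c)([\sigma])\qquad (c'\in\mathcal K).
\end{equation}
For $c\in\partial\mathcal K$, (F3) gives $\inf A_c(\ga)/\ell(\ga)=0$ over the closed orbits. So there is an ergodic invariant measure $\mu$ supported in $\{\delta=0\}$, where $\delta$ is the function of (F3) for $\theta+c$. By (\ref{len}) and (\ref{dual}), its rotation vector is a nonzero outer normal to $\mathcal K$ at $c$.

\begin{Lemma}\label{rational}
At almost every $c\in\partial\mathcal K$ the normal to $\mathcal K$ has a rational direction.
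\end{Lemma}

\begin{proof}
By Alexandrov's theorem, almost every $c\in\partial\mathcal K$ lies on the boundary of a ball contained in $\mathcal K$. Let $r$ be its radius and $\nu$ the outer unit normal at $c$. For a closed curve of class $h\neq0$, (\ref{dual}) gives
\begin{equation}\label{ball}
A_c(\sigma)\geq r\big(|h|-\langle h,\nu\rangle\big)\ge\frac{r\operatorname{dist}(h,\re\nu)^2}{2|h|}.
\end{equation}

The orbits in the support $\Lambda$ of $\mu$ project to curves that do not cross. So they correspond to simple geodesics of a hyperbolic metric. J. Birman and C. Series \cite{BS} divide such geodesics into a number of families polynomial in $L$, each of transverse diameter exponentially small in $L$. Fix finitely many transverse discs that meet every orbit in bounded time. By (F1), their intersection with $\Lambda$ can be partitioned into $N=O(|\log\varepsilon|^C)$ pieces of diameter at most $\varepsilon$.

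Follow a long $\mu$-generic orbit segment, and remove a loop whenever a piece is revisited. Each loop consists of at most $N$ orbit segments of bounded length, joined by jumps of size at most $\varepsilon$. The action of a segment in $\Lambda$ is the increment of the $C^1$ function $u$. So each loop gives a closed curve of length $O(N)$ and action $O(N\varepsilon)$. The rotation vector of $\mu$ lies in the span of the classes of these curves.

By (\ref{ball}), each of these classes is within $O(N\sqrt\varepsilon)$ of $\re\nu$. Any two of them therefore satisfy $|h\wedge h'|=O(N^2\sqrt\varepsilon)$. They are integral, so for small $\varepsilon$ they are all parallel. Hence $\nu$ has a rational direction.
\end{proof}

There are countably many rational directions. The faces of $\mathcal K$ of codimension at least two with rational normal are null sets in $\partial\mathcal K$, and so are the relative boundaries of the facets. Thus the relative interiors of the facets with rational normal form an open set of full measure. The next lemma completes the proof of Theorem B.

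\begin{Lemma}
If $c$ lies in the relative interior of a facet with primitive integral normal $h_0$, then $(M,g,\theta+c)$ satisfies {\rm (G)}.
\end{Lemma}

\begin{proof}
By (\ref{dual}), $A_c(\sigma)\geq r\operatorname{dist}([\sigma],\re h_0)$ for some $r>0$. So every closed curve of small action has its class in $\Z h_0$.

We first show that a recurrent orbit in $\{\delta=0\}$ is closed. Take a short transverse arc centred at a point of its projection. The segment up to the first return, closed along the arc, is a simple closed curve of small action. Its class is therefore $0$ or $\pm h_0$, and (\ref{len}) bounds its length independently of the arc. Shrinking the arc proves the assertion. Applied to the support of $\mu$, it shows that $0\in\mathcal S$.

Suppose now that there are closed orbits $\ga_n$ with $0<A_c(\ga_n)\to0$. A subsequence converges to a compact invariant subset of $\{\delta=0\}$. This subset contains a recurrent orbit, hence a closed orbit $a$. Both $[a]$ and $[\ga_n]$ lie in $\Z h_0$, so their intersection number is zero.

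Choose a thin annulus $S^1\times[-\eta,\eta]$ around the projection of $a$, so thin that the points of $\{\delta=0\}$ over it are close to $a$. For large $n$ the curve $\ga_n$ comes very close to the core. It also leaves the annulus, since otherwise (F3) would make it an iterate of one of two fixed orbits. So it crosses almost all of one half of the annulus. The intersection number is zero, so it crosses that half both inwards and outwards.

In the limit we obtain a forward half-orbit and a backward half-orbit in $\{\delta=0\}$. They lie over the same half of the annulus, and each has its endpoint on the outer boundary. In the universal cover of the annulus they are graphs over half-lines $[t_0,\infty)$ and $(-\infty,t_1]$. By a deck translation we can arrange that $t_0<t_1$, and then the two graphs meet.

Since $\pi$ is injective on $\{\delta=0\}$, the two half-orbits belong to a single orbit, which stays close to $a$ for all time. By expansiveness this orbit is $a$. But it reaches the boundary of the annulus, which is a contradiction.
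\end{proof}

\section{Proof of Theorem C}

Let $E_j(\hbar)$ be the eigenvalues of $P_\hbar$, and let $\varphi$ be a function with $\hat\varphi\in C_c^\infty(0,\infty)$. For an Anosov system the closed orbits are nondegenerate and have zero Maslov index. The semiclassical trace formula \cite{GU,PU} therefore reads
\[\sum_j\varphi\Big(\frac{1/2-E_j(\hbar)}{\hbar}\Big)=\frac1{2\pi}\sum_\ga\frac{\ell(\ga)\,\hat\varphi(\ell(\ga))\,e^{iA(\ga)/\hbar}}{n_\ga\,|\det(I-P_\ga)|^{1/2}}+O(\hbar).\]
The eigenvalues outside a fixed interval around $1/2$ contribute $O(\hbar^\infty)$. A finite sum of exponentials $e^{iA/\hbar}$ with distinct $A$ tends to zero as $\hbar\to0$ only if its coefficients vanish. Hence two Anosov systems that are isospectral at $1/2$ have the same $\mathcal M_{1/2}$. They also have the same area, by the term of the trace formula at time $0$. Theorem A gives the first assertion of (1).

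By adding exact forms we may take all potentials co-closed. An equivalence between finite covers then identifies the potentials exactly, up to sign. Let $\mathsf G$ be the group of isometries of $\widetilde M$ that preserve the lift of $\theta$. Every Anosov system isospectral to $(M,g,\theta)$ is thus equivalent to the quotient of $(\widetilde M,g,\theta)$ by a subgroup of $\mathsf G$ with the same covolume as $\Gamma$.

The group $\mathsf G$ is a closed group of conformal or anticonformal maps of the disc, and it contains a cocompact lattice. So it is discrete or contains $PSL_2(\re)$. The second case is impossible, because (G) implies $\theta\ne0$. A finitely generated group has finitely many subgroups of a given index, and (1) follows.

For (2), note that $P_\hbar$ for the potential $\theta+c$ is $s^2$ times $P_{\hbar/s}$ for the potential $(\theta+c)/s$. For large $s$, the system $(M,g,\theta/s)$ is Anosov and $s(\theta/s)<1$. By Theorem B, the system $(M,g,(\theta+c)/s)$ satisfies (G) for almost every $c$ on the level set $\{s(\theta+c)=s\}$. Condition (G) is a Borel condition on $c$, and $c\mapsto s(\theta+c)$ is convex and proper. The coarea formula now shows that (1) applies, after rescaling, to almost every $c$ outside a bounded set.

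It remains to show that $\mathsf G=\Gamma$ for almost every $c$. When $\mathsf G$ is discrete, its elements lie in the commensurator of $\Gamma$, which is countable. For an isometry $f\notin\Gamma$ in the commensurator, the classes $c$ for which $f$ preserves the lift of $\theta+c$ form an affine subspace.

If this subspace were all of $H^1(M,\re)$, then $f$ would preserve the lifts of all harmonic forms. The group generated by $\Gamma$ and $f$ would be discrete and orientation preserving. It would exhibit $M$ as a branched cover, of degree at least two, of a surface of the same genus. The Riemann--Hurwitz formula excludes this. So the exceptional $c$ lie in a countable union of proper affine subspaces, and (2) follows.

\begin{Remark}{\rm
We have not solved the unmarked problem in general. The proof needs a real-valued action whose minimum isolates finitely many closed orbits. It does not apply to the Laplace spectrum alone, or to the spectrum near an energy above the critical one. Nor does it apply to non-exact fields, for which the trace formula gives the action only modulo a constant. In particular, the question of whether the Laplace isospectral sets of all Anosov surfaces are finite is not settled here.}
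\end{Remark}

\end{document}
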